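\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lower density and Besicovitch's $1/2$-conjecture]{Lower density, mean width, and a proof of Besicovitch's $1/2$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove Besicovitch's $\tfrac12$-conjecture: a set of finite length in
  $\R^n$ is rectifiable if its lower density exceeds $\tfrac12$ almost
  everywhere. The constant is optimal. The theorem also holds in Hilbert
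  spaces, in $L^p$ for $1\le p\le 2$, and in all normed planes.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\R^n$ have finite $s$-dimensional Hausdorff measure. By the
classical density theorem \cite[Theorem 6.2]{Mattila}, the ratio
\begin{equation}\label{eq:ratio}
  \frac{\HH^s\bigl(E\cap B(x,r)\bigr)}{r^s}
\end{equation}
has its upper limit, as $r\downarrow0$, between $1$ and $2^s$ at
$\HH^s$-almost every $x\in E$. K\"aenm\"aki and Suomala \cite{KS} showed that
there are arbitrarily small scales at which a definite amount of this mass
survives the removal of any cone slightly narrower than a half-space. At these
scales $E$ is not one-sided, and this restricts the holes it can have. The
opposite question is whether an irregular set must also have scales at which
it carries no more mass than a one-sided set does. For $s=1$ the one-sided
model is a half-line seen from its endpoint, where \eqref{eq:ratio} equals $1$.

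To state the question precisely, write
\begin{equation*}
  \Theta_*(E,x)=\liminf_{r\downarrow0}\frac{\HH^1\bigl(E\cap B(x,r)\bigr)}{2r}.
\end{equation*}
A set is \emph{rectifiable} if $\HH^1$-almost all of it is covered by countably
many Lipschitz images of subsets of $\R$. It is \emph{purely unrectifiable} if
it meets each such image in an $\HH^1$-null set. In 1928 Besicovitch
\cite[p.~454]{Bes28} conjectured that every purely unrectifiable
$E\subset\R^2$ with $\HH^1(E)<\infty$ satisfies
\begin{equation}\label{eq:half}
  \Theta_*(E,x)\le\tfrac12\qquad\text{for $\HH^1$-almost every }x\in E.
\end{equation}
He proved this with $1-10^{-2576}$ in place of $\tfrac12$, and later
\cite{Bes38} with $\tfrac34$; for $\R^n$, see Moore \cite{Moore}. An example of
Besicovitch, analysed by Dickinson \cite{Dickinson}, shows that $\tfrac12$
cannot be lowered; see also Capdevila Jov\'e \cite{Capdevila}. Preiss and
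Ti\v{s}er \cite{PT} obtained the bound $(2+\sqrt{46})/12\approx0.7319$ in all
metric spaces. Schechter refined it to about $0.7266$, see \cite{DGMV}, and De
Lellis, Glaudo, Massaccesi, and Vittone \cite{DGMV} reached $0.7$ in the plane
by a computer-assisted argument. Farag \cite{Farag1,Farag2} proved
\eqref{eq:half} for sets satisfying an additional flatness condition.

In Theorem \ref{thm:main} we prove the conjecture in every $\R^n$. We show that
if $\HH^1(E)<\infty$, then the set
\begin{equation*}
  \bigl\{x\in E:\Theta_*(E,x)>\tfrac12\bigr\}
\end{equation*}
is rectifiable. The only property of $\R^n$ that we need is that its finite
subsets embed isometrically in $L^1$. The result therefore holds also in
Hilbert spaces, in $L^p$ for $1\le p\le2$, and for every norm on $\R^2$. It is
derived from a quantitative statement, Theorem \ref{thm:curve}, whose constants
do not depend on the dimension. In Theorem \ref{thm:small} we deduce that for
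$0<s<1$ the lower limit of \eqref{eq:ratio} is at most $1$ almost everywhere.

Let us describe the proof in a model case. Suppose that $\lambda>1$ and that a
measure $\mu$ on a set $F$ satisfies $\mu(S)\le\diam(S)$ for all $S$ and gives
mass at least $\lambda r$ to each small ball of radius $r$ centered in $F$. Let
$A\subset F$ be a small piece whose diameter is attained at $p,q\in A$. Then
\begin{equation}\label{eq:holes}
  \dist(p,F\setminus A)+\dist(q,F\setminus A)\le\lambda^{-1}|p-q|,
\end{equation}
since otherwise two disjoint balls centered at $p$ and $q$ would give $A$ too
much mass. Thus every piece is attached to the rest of $F$ by two short links.
We divide $F$ into tiny pieces and join them in stages. A combinatorial lemma
provides a cycle of links whose total length is smaller, by the factor
$\lambda^{-1}$, than the distance that the cycle travels inside the pieces.
When the pieces on such a cycle are merged, the sum of the mean widths of all
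the pieces drops by a fixed multiple of the length of these links. This sum is
at most a constant times $\mu(F)$ at the outset. Hence the total length of all
the links used is bounded, however small the initial pieces are, and $F$ lies
on a curve of finite length.

Comparing the mass of disjoint balls with the diameter of their union goes back
to Besicovitch \cite{Bes38}, and it is also the basis of \cite{PT} and
\cite{DGMV}. In those papers the comparison is used to reach a contradiction
near a single gap of the set. Here it is used only for two balls, and the gaps
are summed over all locations and scales. Mean width has been used to bound the
length of steepest descent curves and self-contracted curves by Manselli and
Pucci \cite{MP} and by Daniilidis, David, Durand-Cartagena, and Lemenant
\cite{DDDL}. The proof of the combinatorial lemma is a variant of the path
rotation argument of P\'osa \cite{Posa}.

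\section{Mean width and connected graphs}

This section concerns finite sets only. We prove an inequality for mean width
and a lemma on directed graphs, and then combine them.

We call a metric space $(X,d)$ an \emph{$L^1$-metric space} if each of its
finite subsets is isometric to a subset of a real space $L^1(\Omega,\nu)$. The
space $\R^n$ is an example: map $x$ to the function
$\theta\mapsto x\cdot\theta$ on $S^{n-1}$ and let $\nu$ be a suitable multiple
of the surface measure. Consequently every Hilbert space is an example. So are
the spaces $L^p$ with $1\le p\le2$, see \cite{BDK}, and all two-dimensional
normed spaces, see \cite{Herz}.

For a nonempty finite set $A\subset L^1(\Omega,\nu)$ we define
\begin{equation*}
  W(A)=\int_\Omega\Bigl(\max_{x\in A}x(\omega)-\min_{x\in A}x(\omega)\Bigr)
  \,d\nu(\omega).
\end{equation*}
For the above embedding of $\R^n$, this is a constant multiple of the mean
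width of the convex hull of $A$. Note that $W(\{x,y\})=d(x,y)$, where
$d(x,y)=\|x-y\|_{L^1}$.

The \emph{length} $\ell(\Gamma)$ of a graph $\Gamma$ with vertices in a metric
space is the sum of $d(x,y)$ over its edges $\{x,y\}$. We regard the components
of a graph as sets of vertices. If $\Gamma$ is a connected graph with vertex
set $A$, then
\begin{equation}\label{eq:W}
  \diam(A)\le W(A)\le\ell(\Gamma).
\end{equation}
Both inequalities are clear for real numbers, and the general case follows by
integration.

\begin{lemma}\label{lem:width}
  Let $A_1,\ldots,A_k$ be finite subsets of $L^1(\Omega,\nu)$, let
  $a_i,b_i\in A_i$ for each $i$, and put $a_{k+1}=a_1$. Then
  \begin{equation*}
    W\Bigl(\bigcup_{i=1}^kA_i\Bigr)\le\sum_{i=1}^kW(A_i)
    -\frac12\sum_{i=1}^kd(a_i,b_i)+\frac12\sum_{i=1}^kd(b_i,a_{i+1}).
  \end{equation*}
\end{lemma}

\begin{proof}
  Choose representatives for the finitely many functions involved, and fix
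  $\omega\in\Omega$ and $t\in\R$. Color a point $x$ red if $x(\omega)\le t$ and
  blue otherwise. Let $\chi(A)=1$ if $A$ contains both colors, and $\chi(A)=0$
  if not. Integrating $\chi(A)$ first in $t$ and then in $\omega$ gives $W(A)$.
  It is therefore enough to show that
  \begin{equation}\label{eq:cut}
    2\chi\Bigl(\bigcup_{i=1}^kA_i\Bigr)\le
    \sum_{i=1}^k\bigl(2\chi(A_i)-\chi(\{a_i,b_i\})\bigr)
    +\sum_{i=1}^k\chi(\{b_i,a_{i+1}\}).
  \end{equation}
  We have $2\chi(A_i)-\chi(\{a_i,b_i\})\ge\chi(\{a_i,b_i\})\ge0$. In
  particular, we may assume that the union contains both colors.

  If both colors occur in the cyclic sequence $a_1,b_1,a_2,\ldots,a_k,b_k$,
  then the color changes at least twice along it, and each change contributes
  at least $1$ to the right side of \eqref{eq:cut}. If only one color occurs in
  the sequence, then some $A_i$ contains a point of the other color. For this
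  $i$ we have $2\chi(A_i)-\chi(\{a_i,b_i\})=2$. Thus \eqref{eq:cut} holds in
  both cases.
\end{proof}

Next, consider a finite nonempty directed graph without loops, possibly with
parallel arcs, in which exactly two arcs leave each vertex. Suppose that to
every arc $e$ we have assigned a \emph{successor} $f(e)$, which is one of the
two arcs leaving the vertex that $e$ enters. Two distinct arcs incident to a
vertex $v$ are \emph{compatible at $v$} if
\begin{itemize}
  \item both enter $v$, or
  \item both leave $v$, or
  \item one of them enters $v$ and the other is its successor.
\end{itemize}
A \emph{path} is a sequence $v_0,e_1,v_1,\ldots,e_k,v_k$, where $k\ge1$, the
vertices are distinct, and the arc $e_i$ joins $v_{i-1}$ and $v_i$ \emph{in
either direction}. A \emph{cycle} is a sequence of the same form in which
$k\ge2$, $v_0=v_k$, the vertices $v_1,\ldots,v_k$ are distinct, and the arcs
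are distinct. A path is \emph{admissible} if $e_i$ and $e_{i+1}$ are compatible
at $v_i$ for $1\le i<k$. For a cycle to be admissible we require in addition
that $e_k$ and $e_1$ are compatible at $v_0$.

\begin{lemma}\label{lem:cycle}
  Every directed graph with successors as above contains an admissible cycle.
\end{lemma}

\begin{proof}
  Given a path $v_0,e_1,\ldots,e_k,v_k$, put $w_i=1$ if $e_i$ is directed from
  $v_{i-1}$ to $v_i$, and $w_i=2$ otherwise. We call $\sum_{i=1}^kw_i3^{-i}$
  the value of the path. A single arc forms an admissible path, and there are
  only finitely many paths. Hence we may choose an admissible path
  $v_0,e_1,\ldots,e_k,v_k$ of maximal value.

  If $e_k$ enters $v_k$, let $e=f(e_k)$. If $e_k$ leaves $v_k$, let $e$ be the
  other arc leaving $v_k$. In both cases $e$ leaves $v_k$, differs from
  $e_1,\ldots,e_k$, and is compatible with $e_k$ at $v_k$. Extending a path
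  increases its value, so $e$ must enter some $v_j$ with $0\le j<k$. If $e$ and
  $e_{j+1}$ are compatible at $v_j$, then
  \begin{equation*}
    v_j,e_{j+1},v_{j+1},\ldots,e_k,v_k,e,v_j
  \end{equation*}
  is an admissible cycle.

  Suppose that they are not compatible at $v_j$. Then $e_{j+1}$ leaves $v_j$,
  so that $w_{j+1}=1$, and $f(e)\ne e_{j+1}$. We claim that the path
  \begin{equation}\label{eq:newpath}
    v_0,e_1,\ldots,e_j,v_j,e,v_k
  \end{equation}
  is admissible. If $j=0$, there is nothing to check. If $j\ge1$ and $e_j$
  enters $v_j$, then $e_j$ and $e$ both enter $v_j$. If $j\ge1$ and $e_j$
  leaves $v_j$, then the two arcs leaving $v_j$ are $e_j$ and $e_{j+1}$, and
  therefore $f(e)=e_j$. This proves the claim.

  The digits of the path \eqref{eq:newpath} are $w_1,\ldots,w_j,2$. Since
  $w_{j+1}=1$ and $\sum_{i=j+2}^kw_i3^{-i}<3^{-j-1}$, its value is larger than
  that of the chosen path. This is a contradiction.
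\end{proof}

\begin{theorem}\label{thm:graph}
  Let $N$ be a finite $L^1$-metric space, $o\in N$, and $0<\tau<1$. Let
  $\Gamma_0$ be a graph with vertex set $N$. Suppose that every nonempty union
  $A$ of components of $\Gamma_0$ with $o\notin A$ contains points $p$ and $q$
  for which
  \begin{equation}\label{eq:attached}
    \dist(p,N\setminus A)+\dist(q,N\setminus A)\le\tau\,d(p,q).
  \end{equation}
  Then there is a connected graph with vertex set $N$ whose length is at most
  \begin{equation*}
    \frac{1+\tau}{1-\tau}\,\ell(\Gamma_0).
  \end{equation*}
\end{theorem}

\begin{proof}
  We may assume that $N\subset L^1(\Omega,\nu)$. Put $K=2\tau/(1-\tau)$. For a
  graph $\Gamma\supset\Gamma_0$ with vertex set $N$, define
  \begin{equation*}
    \Phi(\Gamma)=\ell(\Gamma)+K\sum_AW(A),
  \end{equation*}
  where $A$ runs over the components of $\Gamma$. Among the graphs minimizing
  $\Phi$, let $\Gamma$ be one with the fewest components.

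  Let $A$ be a component of $\Gamma$ with $o\notin A$. By \eqref{eq:attached},
  we can fix $p,q\in A$ and $p',q'\in N\setminus A$ such that
  \begin{equation}\label{eq:both}
    d(p,p')+d(q,q')\le\tau\,d(p,q).
  \end{equation}
  In particular, $p\ne q$. We call the ordered pairs $(p,p')$ and $(q,q')$ the
  \emph{links} of $A$. Since $d(p,q)\le d(y,p)+d(y,q)$, it follows from
  \eqref{eq:both} that for each $y\in A$ at least one link $(z,z')$ of $A$
  satisfies
  \begin{equation}\label{eq:one}
    d(z,z')\le\tau\,d(y,z).
  \end{equation}

  Let $\Gamma'$ be the graph obtained by adding all the links to $\Gamma$ as
  edges. Using \eqref{eq:both}, \eqref{eq:W}, and $\tau\le K$, we get
  \begin{equation*}
    \ell(\Gamma')\le\Phi(\Gamma)\le\Phi(\Gamma_0)\le(1+K)\ell(\Gamma_0)
    =\frac{1+\tau}{1-\tau}\,\ell(\Gamma_0).
  \end{equation*}
  It remains to show that $\Gamma'$ is connected.

  Suppose that $\Gamma'$ has a component $M$ with $o\notin M$. We form a
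  directed graph whose vertices are the components of $\Gamma$ contained in
  $M$. Its arcs are their links, a link $(x,y)$ being directed from the
  component containing $x$ to the component containing $y$. There are no loops,
  and exactly two arcs leave each vertex. If the link $(x,y)$ enters $A$, we
  choose as its successor a link $(z,z')$ of $A$ satisfying \eqref{eq:one}.

  Lemma \ref{lem:cycle} gives an admissible cycle. List its vertices in cyclic
  order as $A_1,\ldots,A_k$, where $k\ge2$ and the indices are taken modulo
  $k$. Denote the endpoints of the link following $A_i$ on the cycle by
  $b_i\in A_i$ and $a_{i+1}\in A_{i+1}$, whatever its direction. We claim that
  the links of the cycle which leave $A_i$ have total length at most
  $\tau\,d(a_i,b_i)$. If there are no such links, this is trivial. If there are
  two, it is \eqref{eq:both}. If there is exactly one, then by compatibility it
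  is the successor of the link of the cycle that enters $A_i$, and the claim is
  \eqref{eq:one}. Every link of the cycle leaves exactly one of the sets $A_i$,
  and hence
  \begin{equation*}
    \Lambda:=\sum_{i=1}^kd(b_i,a_{i+1})\le\tau\sum_{i=1}^kd(a_i,b_i).
  \end{equation*}
  Lemma \ref{lem:width} now yields
  \begin{equation*}
    W\Bigl(\bigcup_{i=1}^kA_i\Bigr)
    \le\sum_{i=1}^kW(A_i)-\frac12\Bigl(\frac1\tau-1\Bigr)\Lambda
    =\sum_{i=1}^kW(A_i)-\frac{\Lambda}{K}.
  \end{equation*}
  Add the edges $\{b_i,a_{i+1}\}$ to $\Gamma$. This increases the length by at
  most $\Lambda$, merges $A_1,\ldots,A_k$ into one component, and leaves the
  other components unchanged. Thus $\Phi$ does not increase while the number of
  components decreases, contrary to the choice of $\Gamma$.
\end{proof}

\section{Sets with large lower density}

In a metric space we write $B(x,r)$ for the closed ball and $U(x,r)$ for the
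open ball, the latter being empty when $r\le0$. As usual, $\HH^s_\eta(E)$ is
the infimum of $\sum_i\diam(S_i)^s$ over countable covers of $E$ by sets of
diameter at most $\eta$, and $\HH^s(E)=\sup_{\eta>0}\HH^s_\eta(E)$.

We need two standard facts. The first is that if $X$ is a metric space with
$\HH^1(X)<\infty$ and $F\subset X$ is a Borel set, then
\begin{equation}\label{eq:zero}
  \lim_{r\downarrow0}\frac{\HH^1\bigl(B(x,r)\setminus F\bigr)}{r}=0
  \qquad\text{for $\HH^1$-almost every }x\in F.
\end{equation}
See \cite[2.10.19(4)]{Federer}, or \cite[Theorem 6.2(2)]{Mattila} for the
Euclidean case. The second is a form of the upper convex density theorem, and
we include its short proof.

\begin{lemma}\label{lem:straight}
  Let $E$ be a Borel subset of a metric space with $0<\HH^1(E)<\infty$, and let
  $\eps>0$. There is a bounded Borel set $F\subset E$ such that $\HH^1(F)>0$
  and $\HH^1(S)\le(1+\eps)\diam(S)$ for all Borel sets $S\subset F$.
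\end{lemma}

\begin{proof}
  Choose $\eta>0$ with $\HH^1_\eta(E)>\HH^1(E)/(1+\eps)$. Take a maximal
  disjoint family of Borel sets $S_i\subset E$ satisfying $\diam(S_i)\le\eta$
  and $\HH^1(S_i)>(1+\eps)\diam(S_i)$. The family is countable, since its
  members have positive measure. The set $E'=E\setminus\bigcup_iS_i$ has
  positive measure, for otherwise
  \begin{equation*}
    \HH^1_\eta(E)\le\sum_i\diam(S_i)\le\HH^1(E)/(1+\eps).
  \end{equation*}
  As $E'$ can be covered by countably many closed sets of diameter at most
  $\eta$, it has a Borel subset $F$ with $\HH^1(F)>0$ and $\diam(F)\le\eta$.
  This set has the required property by the maximality of the family.
\end{proof}

The next theorem reduces the problem to Theorem \ref{thm:graph}. In the
application, part of the mass of a ball centered in $F$ may lie outside $F$,
and we control this part only for balls centered in a subset $G$. We therefore
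approximate $F$ by a finite set whose mesh grows with the distance from $G$.

\begin{theorem}\label{thm:curve}
  For each $\lambda>1$ there are constants $\eps=\eps(\lambda)>0$ and
  $C=C(\lambda)<\infty$ with the following property. Let $\mu$ be a finite
  Borel measure on an $L^1$-metric space $X$, let $F\subset X$ be a bounded
  Borel set, let $\emptyset\ne G\subset F$, and let $r_0>0$. Suppose that
  \begin{alignat}{2}
    \mu\bigl(U(x,r)\bigr)&\ge\lambda r
      &\qquad&\text{for all $x\in F$ and $0<r\le r_0$},\label{eq:lower}\\
    \mu(S)&\le(1+\eps)\diam(S)
      &&\text{for all Borel sets $S\subset F$},\label{eq:upper}\\
    \mu\bigl(U(x,r)\setminus F\bigr)&\le\eps r
      &&\text{for all $x\in G$ and $0<r\le r_0$}.\label{eq:outside}
  \end{alignat}
  Then $G$ is the image of a subset of $[0,L]$ under a $1$-Lipschitz map, where
  \begin{equation*}
    L=C\bigl(1+\diam(F)/r_0\bigr)\mu(X).
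  \end{equation*}
\end{theorem}

\begin{proof}
  Put $\tau=(\lambda+1)/(2\lambda)$. Since $\tau<1<\lambda\tau$, we may choose
  $0<\eps<\min\{\tfrac1{11},\lambda-1\}$ so small that
  \begin{equation}\label{eq:eps}
    (\lambda-\eps)(\tau-4\eps)-2\eps>(1+\eps)(1+4\eps).
  \end{equation}
  Let $\delta=r_0/11$, fix $0<t<\delta$, and define
  \begin{equation*}
    R(x)=\min\{\delta,\ \dist(x,G)+t\}.
  \end{equation*}
  The function $R$ is $1$-Lipschitz, $t\le R\le\delta$, and $R=t$ on $G$. If
  $x\in F$, $R(x)<\delta$, and $r\le10\delta$, then
  \begin{equation}\label{eq:inF}
    \mu\bigl(F\cap U(x,r)\bigr)\ge(\lambda-\eps)r-\eps R(x).
  \end{equation}
  This is trivial for $r\le0$. For $r>0$, take $g\in G$ with $d(x,g)<R(x)$.
  Then $U(x,r)\subset U\bigl(g,r+R(x)\bigr)$ and $r+R(x)\le r_0$, so
  \eqref{eq:inF} follows from \eqref{eq:lower} and \eqref{eq:outside}.

  \emph{The finite set.} Consider sets $N\subset F$ such that
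  $d(x,y)\ge\eps\min\{R(x),R(y)\}$ for all distinct $x,y\in N$. For such
  points,
  \begin{equation*}
    R(x)+R(y)\le2\min\{R(x),R(y)\}+d(x,y)\le3d(x,y)/\eps.
  \end{equation*}
  The balls $U\bigl(x,\eps R(x)/3\bigr)$, $x\in N$, are thus disjoint, and
  \eqref{eq:lower} gives
  \begin{equation}\label{eq:sumR}
    \sum_{x\in N}R(x)\le3\mu(X)/\eps.
  \end{equation}
  Since $R\ge t$, these sets have bounded cardinality. We fix a maximal one and
  call it $N$. By maximality,
  \begin{equation}\label{eq:net}
    \dist(y,N)\le\eps R(y)\qquad\text{for all }y\in F.
  \end{equation}
  Let $Z$ be a maximal subset of $N$ whose points have mutual distances at
  least $\delta$, and fix $o\in Z$. Every point of $N$ is at distance less than
  $\delta$ from $Z$. By \eqref{eq:lower}, the set $Z$ has at most
  $2\mu(X)/\delta$ points.

  \emph{The initial graph.} Let $x\in N$ satisfy $R(x)<\delta$. By
  \eqref{eq:inF}, the set $F\cap U\bigl(x,10R(x)\bigr)$ has measure at least
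  $9R(x)$. Its diameter then exceeds $4R(x)$ by \eqref{eq:upper}, so it
  contains a point $y$ with $d(x,y)>2R(x)$. As
  $\eps R(y)\le11\eps R(x)\le R(x)$, applying \eqref{eq:net} to $y$ gives a
  point $x'\in N$ with
  \begin{equation}\label{eq:partner}
    R(x)\le d(x,x')\le11R(x).
  \end{equation}
  We define a graph $\Gamma_0$ with vertex set $N$ as follows. Each $x\in N$
  with $R(x)<\delta$ is joined to $x'$. In addition, $o$ is joined to each
  $x\in N\setminus\{o\}$ for which $x\in Z$ or $R(x)=\delta$. By
  \eqref{eq:sumR}, at most $3\mu(X)/(\eps\delta)$ points of $N$ satisfy
  $R(x)=\delta$. Using also \eqref{eq:partner}, we obtain
  \begin{equation}\label{eq:length}
  \begin{split}
    \ell(\Gamma_0)&\le\frac{33\mu(X)}{\eps}
      +\Bigl(2+\frac3\eps\Bigr)\frac{\mu(X)}{\delta}\diam(F)\\
    &\le\frac{55}{\eps}\bigl(1+\diam(F)/r_0\bigr)\mu(X).
  \end{split}
  \end{equation}
  This bound does not depend on $t$.

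  \emph{Verification of \eqref{eq:attached}.} Let $A$ be a nonempty union of
  components of $\Gamma_0$ with $o\notin A$, and choose $p,q\in A$ with
  $d(p,q)=D:=\diam(A)$. Then $A\cap Z=\emptyset$, and every $x\in A$ satisfies
  $R(x)<\delta$ and $x'\in A$. By \eqref{eq:partner},
  \begin{equation*}
    0<R(x)\le D\qquad\text{for all }x\in A.
  \end{equation*}
  Suppose that \eqref{eq:attached} fails for $p$ and $q$. Then we can write
  $\tau D=r_p+r_q$ with
  \begin{equation*}
    0\le r_p\le\dist(p,N\setminus A),\qquad 0\le r_q\le\dist(q,N\setminus A).
  \end{equation*}
  Both $r_p$ and $r_q$ are less than $\delta$, because $Z\subset N\setminus A$.
  Let
  \begin{equation*}
    S=F\cap\bigl(U(p,r_p-2\eps D)\cup U(q,r_q-2\eps D)\bigr).
  \end{equation*}
  The two balls are disjoint since $r_p+r_q<d(p,q)$. Hence \eqref{eq:inF} gives
  \begin{equation}\label{eq:Smass}
    \mu(S)\ge\bigl((\lambda-\eps)(\tau-4\eps)-2\eps\bigr)D.
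  \end{equation}
  On the other hand, let $y\in F\cap U(p,r_p-2\eps D)$. Then
  $R(y)\le R(p)+d(p,y)\le2D$, so by \eqref{eq:net} there is $x\in N$ with
  $d(x,y)\le2\eps D$. This point satisfies
  $d(p,x)<r_p\le\dist(p,N\setminus A)$, and so it belongs to $A$. The same
  argument applies to the ball centered at $q$. Thus every point of $S$ is
  within distance $2\eps D$ of $A$, and $\diam(S)\le(1+4\eps)D$. Now
  \eqref{eq:upper} and \eqref{eq:Smass} contradict \eqref{eq:eps}. This proves
  \eqref{eq:attached}.

  \emph{Passage to the limit.} Set $C=110(1+\tau)/\bigl(\eps(1-\tau)\bigr)$. By
  Theorem \ref{thm:graph} and \eqref{eq:length}, there is a connected graph on
  $N$ of length at most $L/2$. Going around one of its spanning trees, we get a
  walk of length at most $L$ that visits all of $N$. For $x\in N$, let
  $v(x)\in[0,L]$ be the distance traveled up to the first visit to $x$. Then
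  $d(x,y)\le|v(x)-v(y)|$ for all $x,y\in N$.

  For each $g\in G$, use \eqref{eq:net} to choose $x_g\in N$ with
  $d(g,x_g)\le t$. The function $u(g)=v(x_g)$ satisfies
  \begin{equation}\label{eq:almost}
    d(g,h)\le|u(g)-u(h)|+2t\qquad\text{for all }g,h\in G.
  \end{equation}
  So, for every $0<t<\delta$, the functions satisfying \eqref{eq:almost} form a
  nonempty closed subset of the compact product space $[0,L]^G$. These subsets
  decrease as $t\downarrow0$, and therefore they have a common element $u$. It
  satisfies $d(g,h)\le|u(g)-u(h)|$ for all $g,h\in G$. Hence $u$ is injective,
  and $u^{-1}\colon u(G)\to G$ is the desired map.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
  Let $E$ be a subset of $\R^n$, or of any $L^1$-metric space, with
  $\HH^1(E)<\infty$. Then the set
  \begin{equation*}
    \bigl\{x\in E:\Theta_*(E,x)>\tfrac12\bigr\}
  \end{equation*}
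  is rectifiable. In particular, $E$ is rectifiable if $\Theta_*(E,x)>\tfrac12$
  for $\HH^1$-almost every $x\in E$, and \eqref{eq:half} holds if $E$ is purely
  unrectifiable.
\end{theorem}

\begin{proof}
  We work in the metric space $X=E$, on which $\mu=\HH^1$ is a finite Borel
  measure. The set in the statement is the union, over rational $\lambda>1$ and
  $r_1>0$, of the sets
  \begin{equation*}
    E_{\lambda,r_1}=\bigl\{x\in X:\mu\bigl(U(x,r)\bigr)\ge\lambda r
    \text{ for all }0<r\le r_1\bigr\}.
  \end{equation*}
  These are closed in $X$, since $U\bigl(y,r-d(x,y)\bigr)\subset U(x,r)$. It is
  enough to prove that each of them is rectifiable.

  Fix $\lambda$ and $r_1$, and let $\eps=\eps(\lambda)$ be given by Theorem
  \ref{thm:curve}. Take a maximal disjoint family of rectifiable Borel subsets
  of $E_{\lambda,r_1}$ having positive measure. The family is countable. Let
  $E'$ be the part of $E_{\lambda,r_1}$ that it does not cover, and suppose
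  that $\mu(E')>0$.

  By Lemma \ref{lem:straight}, there is a bounded Borel set $F\subset E'$ of
  positive measure satisfying \eqref{eq:upper}. For $0<r_0\le r_1$, put
  \begin{equation*}
    G=\bigl\{x\in F:\mu\bigl(U(x,r)\setminus F\bigr)\le\eps r
    \text{ for all }0<r\le r_0\bigr\}.
  \end{equation*}
  The function $x\mapsto\mu\bigl(U(x,r)\setminus F\bigr)$ is lower
  semicontinuous, so $G$ is relatively closed in $F$ and hence Borel. By
  \eqref{eq:zero}, we can choose $r_0$ so small that $\mu(G)>0$. Conditions
  \eqref{eq:lower}--\eqref{eq:outside} now hold, and Theorem \ref{thm:curve}
  shows that $G$ is rectifiable. This contradicts the maximality of the family.
  Thus $\mu(E')=0$, and $E_{\lambda,r_1}$ is rectifiable.
\end{proof}

\begin{remark}
  The example in \cite{Bes38,Dickinson} is a purely unrectifiable planar set of
  positive and finite length whose lower density equals $\tfrac12$ almost
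  everywhere. Theorem \ref{thm:main} is therefore sharp in $\R^n$ for all
  $n\ge2$. Measurable rectifiable subsets of $\R^n$ of finite length have
  density $1$ almost everywhere, see \cite[Theorem 17.6]{Mattila}. It follows
  that for every $\HH^1$-measurable $E\subset\R^n$ with $\HH^1(E)<\infty$,
  \begin{equation*}
    \Theta_*(E,x)\in\bigl[0,\tfrac12\bigr]\cup\{1\}
    \qquad\text{for $\HH^1$-almost every }x\in E.
  \end{equation*}
\end{remark}

\begin{remark}
  When the density bounds are uniform, there is no exceptional set. Let $\mu$
  be a Borel measure on $\R^n$ with compact support $F$. Suppose that
  $\mu(S)\le\diam(S)$ for all Borel sets $S$ and that \eqref{eq:lower} holds
  with some $\lambda>1$. Taking $G=F$ in Theorem \ref{thm:curve} and extending
  the Lipschitz map to $[0,L]$, we see that all of $F$ lies on one curve of
  length at most $C(\lambda)\bigl(1+\diam(F)/r_0\bigr)\mu(F)$.
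\end{remark}

\section{Sets with small dimension}

Since Theorem \ref{thm:main} holds in all $L^1$-metric spaces, a change of
metric gives the corresponding bound in dimensions below one. No assumption of
unrectifiability is needed there.

\begin{theorem}\label{thm:small}
  Let $0<s<1$ and let $E\subset\R^n$ satisfy $\HH^s(E)<\infty$. Then
  \begin{equation*}
    \liminf_{r\downarrow0}\frac{\HH^s\bigl(E\cap B(x,r)\bigr)}{r^s}\le1
  \end{equation*}
  for $\HH^s$-almost every $x\in E$.
\end{theorem}

\begin{proof}
  Let $X$ be $\R^n$ with the metric $d(x,y)=|x-y|^s$. Equip
  $\R^n\times[0,2\pi]$ with the measure $|\xi|^{-n-s}\,d\xi\,dt$, and put
  $\varphi_x(\xi,t)=\cos(x\cdot\xi+t)-\cos t$. By rotation and scaling,
  \begin{equation*}
    \|\varphi_x-\varphi_y\|_{L^1}
    =8\int_{\R^n}\bigl|\sin\bigl((x-y)\cdot\xi/2\bigr)\bigr|\,|\xi|^{-n-s}\,d\xi
    =c|x-y|^s,
  \end{equation*}
  where $0<c<\infty$ because $0<s<1$. Thus $X$ is an $L^1$-metric space. Its
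  one-dimensional Hausdorff measure is the Euclidean $\HH^s$, and its balls of
  radius $r^s$ are the Euclidean balls of radius $r$. By Theorem
  \ref{thm:main}, it suffices to show that $X$ is purely unrectifiable.

  Let $K\subset\R$, and let $\gamma\colon K\to\R^n$ satisfy
  $|\gamma(a)-\gamma(b)|\le M|a-b|^{1/s}$. We have to show that
  $\HH^s\bigl(\gamma(K)\bigr)=0$. Restricting to bounded sets and extending by
  continuity, we may assume that $K$ is compact. Given $a<b$ in $K$ and $h>0$,
  divide $[a,b]$ by finitely many points of $K$ into intervals, each of which
  either has length at most $h$ or has its interior outside $K$. With $\LL^1$
  denoting Lebesgue measure, this gives
  \begin{equation*}
    |\gamma(a)-\gamma(b)|\le M\LL^1\bigl([a,b]\setminus K\bigr)^{1/s}
    +Mh^{1/s-1}(b-a).
  \end{equation*}
  Letting $h\downarrow0$, we get
  $\diam\bigl(\gamma(K\cap I)\bigr)^s\le M^s\LL^1(I\setminus K)$ for every
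  interval $I$. We can cover $K$ by finitely many intervals $I_j$ with
  $\sum_j\LL^1(I_j\setminus K)$ as small as we wish, and hence
  $\HH^s\bigl(\gamma(K)\bigr)=0$.
\end{proof}

\begin{remark}
  In the proof of Theorem \ref{thm:main}, the embedding in $L^1$ serves only to
  produce a set function $W$ satisfying \eqref{eq:W} and Lemma \ref{lem:width}.
  We make no claim about metric spaces without such a function, or about the
  analogous problem for $\HH^m$ with $m\ge2$.
\end{remark}

\end{document}
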